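# Sharp remainders in Weyl's law for the Maxwell and Stokes eigenvalue problems on Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the eigenvalues below $k^2$ of the Maxwell and Stokes problems on a bounded Lipschitz domain in $\mathbb R^d$. For both problems we prove Weyl's law with remainder $O(k^{d-1})$. The Maxwell cavity may contain finitely many homogeneous media separated by Lipschitz interfaces. The proof uses the principle behind nonconforming virtual elements: when an interface condition is imposed through finitely many moments, the conformity error affects the spectrum only to second order. The order of the remainder is attained by the Stokes problem on every Lipschitz domain. For an empty cavity we also find the second term of all Riesz means of positive order, which vanishes exactly when $d=3$.

**Keywords:** Weyl's law, Maxwell eigenvalues, Stokes eigenvalues, Lipschitz domain, nonconforming virtual element

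## 1. Introduction

Weyl's law goes back to the problem of counting the eigenfrequencies of an electromagnetic cavity $\Omega\subset\mathbb R^3$ [33]. The number of frequencies below $k$ is asymptotic to $|\Omega|k^3/(3\pi^2)$. For a smooth wall the remainder is $O(k^2)$ [29], and the term proportional to the area of the wall vanishes on average [4].

Much less is known when the cavity has edges, corners or material interfaces. The fields then fail to belong to $H^1$, and Dirichlet–Neumann bracketing does not apply. The leading term for Lipschitz cavities is due to Birman and Solomyak [6]. It was extended to nonsmooth coefficients in [5] and to all dimensions in [12]. To our knowledge, the best remainder on Lipschitz domains is that of Veniaminov [31], which is a larger power of $k$ than $k^2$. For the Stokes operator, the leading term is due to Métivier [21], and remainder estimates for smooth boundaries are given in [3, 19].

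In this paper we prove the remainder estimate $O(k^{d-1})$ on every bounded Lipschitz domain, for the Maxwell problem with piecewise constant coefficients (Theorem 5.1) and for the Stokes problem (Theorem 5.2). For an empty cavity we also prove two-term asymptotics of the Riesz means (Theorem 6.1). This is the electromagnetic counterpart of a theorem of Frank and Larson [13].

Our starting point is the analysis by Gardini, Manzini and Vacca [14] of the nonconforming virtual element method of [2]. There, cells of general shape are coupled through moments, the discrete functions solve local differential problems, and the conformity error enters the eigenvalues with double order. We reverse the roles of the spaces. The reference space consists of functions that vanish on all cell boundaries. The true energy space, restricted by $O(k^{d-1})$ moment conditions, is a nonconforming approximation of it. This controls all eigenvalues below $k^2$ at once, without any regularity of the fields. The use of finitely many constraints also recalls Weinstein's intermediate problems [32], and a one-sided comparison of Maxwell and Dirichlet eigenvalues appears in [28].

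The reduction leaves a scalar problem on each cell. The published remainder estimates for it contain Courant's logarithm [10, 17, 24], so we include a complete proof of the estimate that we need. That part is auxiliary, and we claim no priority for it.

The paper is organized as follows. Section 2 states the eigenvalue problems. Section 3 introduces the nonconforming spaces and estimates the conformity error. Section 4 treats a single cell. Section 5 proves the remainder estimates, and Section 6 studies the boundary term. Section 7 contains our conclusions.

## 2. The continuous eigenvalue problems

Let $d\ge2$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ inner product and norm, and we set
$$L_{\gamma,d}=(2\pi)^{-d}\int_{|\xi|<1}(1-|\xi|^2)^\gamma\,d\xi,\qquad c_d=L_{0,d}.$$
For a vector field, $\operatorname{curl}v=(\partial_iv_j-\partial_jv_i)_{i<j}$. The space $H_0(\operatorname{curl};\Omega)$ consists of the $L^2$ fields whose extension by zero has square-integrable curl on $\mathbb R^d$.

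**(A0) Domain and coefficients.** The set $\Omega\subset\mathbb R^d$ is bounded and open, with Lipschitz boundary. It contains finitely many disjoint open sets $P$ with Lipschitz boundary, called *cells*, whose closures cover it. The coefficients $\varepsilon,\mu$ take positive constant values $\varepsilon_P,\mu_P$ on each cell.

Define
$$\mathcal X=\{v\in H_0(\operatorname{curl};\Omega):\operatorname{div}\varepsilon v\in L^2(\Omega)\},\qquad \mathcal X_c=\{v\in\mathcal X:\operatorname{div}\varepsilon v=0\},$$
and $\mathcal S=\{v\in H^1_0(\Omega)^d:\operatorname{div}v=0\}$.

The Maxwell problem is: *find $(\lambda,u)\in\mathbb R\times\mathcal X_c$, $u\ne0$, such that*
$$(\mu^{-1}\operatorname{curl}u,\operatorname{curl}v)=\lambda(\varepsilon u,v)\qquad\forall v\in\mathcal X_c.\tag{2.1}$$
The Stokes problem is: *find $(\lambda,u)\in\mathbb R\times\mathcal S$, $u\neq0$, such that*
$$(\nabla u,\nabla v)=\lambda(u,v)\qquad\forall v\in\mathcal S.\tag{2.2}$$
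Both spectra are discrete, since $\mathcal X$ and $\mathcal S$ embed compactly in $L^2$ [27]. We denote by $N_{\rm M}(k)$ and $N_{\rm S}(k)$ the numbers of eigenvalues below $k^2$, counted with multiplicity.

We use two unconstrained problems, each given by a space $\mathcal V$, an energy $a$ and a mass form:

- **(F1)** $\mathcal V=\mathcal X$, $\ a(v,v)=\int\big(\mu^{-1}|\operatorname{curl}v|^2+\varepsilon^{-2}\mu^{-1}|\operatorname{div}\varepsilon v|^2\big)$, with mass $\int\varepsilon|v|^2$.
- **(F2)** $\mathcal V=H^1_0(\Omega)$, $\ a(v,v)=\int\varepsilon|\nabla v|^2$, with mass $\int\varepsilon^2\mu v^2$.

Let $N_1,N_2$ be their counting functions, and let $A$ be the operator of (F2). Every $v\in\mathcal X$ splits as $v_c+\nabla\varphi$, with $v_c\in\mathcal X_c$ and $\varphi$ in the domain of $A$. The splitting is orthogonal for both forms of (F1). On gradients, these forms are the products of $A\varphi$ with $A\varphi$ and with $\varphi$, taken in the mass form of (F2). Therefore
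$$N_{\rm M}=N_1-N_2.\tag{2.3}$$

We also recall from [13, Theorem 1.1] that the Dirichlet eigenvalues $\lambda_j$ of a bounded Lipschitz set $P$ satisfy, as $k\to\infty$,
$$\sum_j(k^2-\lambda_j)_+=L_{1,d}|P|k^{d+2}-\tfrac14L_{1,d-1}|\partial P|k^{d+1}+o(k^{d+1}).\tag{2.4}$$

## 3. The nonconforming virtual element spaces

### 3.1. Scaling and basic setting

In all proofs we dilate the sets by the factor $k$ and keep their names. Eigenvalues below $k^2$ then become eigenvalues below $1$. We assume that $k$ is large and set $M=k^{d-1}$. The constants $C,c>0$ do not depend on $k$.

Section 4 requires a third setting:

- **(F3)** $\mathcal V=H^1(\mathbb T)$ and $a(v,v)=\|\nabla v\|^2$. Here $\mathbb T$ is the flat torus of side $k^2$. It has two cells, a dilated Lipschitz set $P$ and $E=\mathbb T\setminus\overline P$.

In each setting, let $\delta$ be the distance to the union of the cell boundaries, and put
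$$\omega=(1+\delta)^{-d-1}.$$
Since the boundaries are Lipschitz,
$$|\{\delta<r\}|\le C(Mr+r^d)\quad(r\ge1),\qquad\int\omega\le CM.\tag{3.1}$$
Inside the cells other than $E$, the term $r^d$ can be omitted.

Let $m=d$ in (F1) and $m=1$ otherwise. The *conforming space* is the closed subspace
$$\mathcal V_0=\bigoplus_{\text{cells }P}H^1_0(P)^m\subset\mathcal V.$$
On it, $a(v,v)=\sum_P\alpha_P\|\nabla v\|_{L^2(P)}^2$, where $\alpha_P$ equals $\mu_P^{-1}$, $\varepsilon_P$ and $1$ in the three settings.

We can write $a(v,v)=\|\mathcal Dv\|^2$ with a first-order operator $\mathcal D$. For a real Lipschitz function $g$ and $v\in\mathcal V$, we have $gv\in\mathcal V$ and $\mathcal D(gv)=g\mathcal Dv+\sigma(\nabla g)v$, where $|\sigma(\xi)v|\le C|\xi||v|$. Hence
$$a(gv,gv)=a(v,g^2v)+\|\sigma(\nabla g)v\|^2.\tag{3.2}$$
If $g$ vanishes near the cell boundaries, then $gv\in\mathcal V_0$. In (F1), this holds because a compactly supported $L^2$ field with curl and divergence in $L^2$ belongs to $H^1$.

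For a bounded real function $U$, let
$$q_U(v)=a(v,v)-\int U|v|^2.$$
The index $\operatorname{ind}(q;\mathcal V)$ is the largest dimension of a subspace on which $q$ is negative definite. Imposing $p$ linear conditions lowers it by at most $p$. If a linear map $\mathcal C$ satisfies $q'(\mathcal Cv)\le q(v)$, then the index of $q'$ is at least that of $q$.

### 3.2. Local moments

The next lemma replaces the regularity that Maxwell fields lack. It rests on the bi-Lipschitz stability of the spectrum on differential forms, observed by Dodziuk [11].

**Lemma 3.1.** *Let $B$ be a ball of radius $2$ and let $\Lambda\ge1$. There are at most $C\Lambda^{d/2}$ functions in $L^2$ such that $\Lambda\|v\|^2\le a(v,v)$ for every $v\in\mathcal V$ that vanishes outside $B$ and is orthogonal to them.*

*Proof.* For (F2) and (F3), expand $v$ in a sine series on a cube containing $B$.

Consider (F1). The set $B\cap\Omega$ lies in a set $Q\subset\Omega$ which is either a cube or the region between a piece of the boundary graph and a translate of it. A bi-Lipschitz map with uniform constants takes $Q$ to a cube $\widehat Q$ of fixed size. We have $v\in H_0(\operatorname{curl};Q)$.

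Write $v=v_c+\nabla\varphi$, where $\varphi\in H^1_0(Q)$ and $\varepsilon v_c\perp\nabla H^1_0(Q)$. Then $\|v_c\|$ is comparable to the distance from $v$ to $\nabla H_0^1(Q)$. This distance and the norms $\|\operatorname{curl}v\|$, $\|\nabla\varphi\|$, $\|\varphi\|$ change by bounded factors when $v$ is pulled back to $\widehat Q$ as a $1$-form.

On $\widehat Q$ we reflect and expand in Fourier series. If the lowest $C\Lambda'^{d/2}$ coefficients of $v$ and $\varphi$ vanish, then
$$\Lambda'\|v_c\|^2\le\|\operatorname{curl}v\|^2,\qquad\Lambda'\|\varphi\|^2\le\|\nabla\varphi\|^2.$$
These coefficients are $L^2$-continuous functionals of $v$. Since $(\varepsilon\nabla\varphi,\nabla\varphi)=-(\operatorname{div}\varepsilon v,\varphi)$, the second inequality gives $\Lambda'\|\nabla\varphi\|^2\le C\|\operatorname{div}\varepsilon v\|^2$. Take $\Lambda'=C\Lambda$. ∎

### 3.3. Virtual functions and the conformity error

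Equip $\mathcal V$ with the inner product $\langle u,v\rangle=a(u,v)+(u,v)$, and decompose
$$v=v_0+w,\qquad v_0\in\mathcal V_0,\quad w\perp\mathcal V_0.$$
The *virtual part* $w$ solves $-\alpha_P\Delta w+w=0$ in every cell.

For $g\in L^2$, let $Tg\in\mathcal V_0$ satisfy $\langle Tg,z\rangle=(g,z)$ for all $z\in\mathcal V_0$. The *conformity error* is
$$\mathcal N(g,v)=(g,v)-\langle Tg,v\rangle=(g,w).$$
By Green's formula, it is a moment of the traces of $v$ against the fluxes of $Tg$ on the cell boundaries. A finite family $\mathcal G\subset L^2$ defines the *nonconforming space*
$$\mathcal V^{nc}=\{v\in\mathcal V:\ \mathcal N(g,v)=0\ \ \forall g\in\mathcal G\}.$$

**Lemma 3.2.** *For every $\Lambda\ge1$ there is a family $\mathcal G$ with at most $C\Lambda^{d/2}M$ members such that*
$$\Lambda\int\omega^{-1}|w|^2\le\langle w,w\rangle\qquad\forall v\in\mathcal V^{nc}.$$

*Proof.* We first use Agmon's argument [1]. Let $g=(\delta-1)_+^{(d+1)/2}$. Then $g^2w\in\mathcal V_0$, so $\langle w,g^2w\rangle=0$. Identity (3.2) gives
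$$\|gw\|^2\le C\int(1+\delta)^{d-1}|w|^2.$$
For a large fixed $R$, the part of the right-hand side where $\delta\ge R$ can be absorbed. Thus
$$\int\omega^{-1}|w|^2\le C\int_{\{\delta<R\}}|w|^2.$$

By (3.1), we can cover $\{\delta<R\}$ by $O(M)$ unit balls whose doubles $B_i$ have bounded overlap. Choose uniformly Lipschitz cutoffs $\chi_i$, equal to $1$ on the unit balls and supported in $B_i$. Let $g_{ij}$ be the functions of Lemma 3.1 for $B_i$ and a parameter $\Lambda'$, and set $\mathcal G=\{\chi_ig_{ij}\}$. For $v\in\mathcal V^{nc}$ the lemma applies to each $\chi_iw$, whence
$$\Lambda'\int_{\{\delta<R\}}|w|^2\le\sum_ia(\chi_iw,\chi_iw)\le C\langle w,w\rangle.$$
Take $\Lambda'=C\Lambda$. ∎

The following is our version of the double-order estimate of [14].

**Theorem 3.3.** *In each of (F1)–(F3), if $|U|\le\Lambda$ and $\Lambda\ge1$, then*
$$\operatorname{ind}(q_U;\mathcal V_0)\le\operatorname{ind}(q_U;\mathcal V)\le\operatorname{ind}(q_{U+\omega};\mathcal V_0)+C\Lambda^dM.$$

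*Proof.* The first inequality follows from inclusion. For the second, orthogonality and Young's inequality give
$$\begin{aligned}q_U(v)&=q_U(v_0)+\langle w,w\rangle-\int(1+U)(2v_0\cdot w+|w|^2)\\&\ge q_{U+\omega}(v_0)+\langle w,w\rangle-6\Lambda^2\int\omega^{-1}|w|^2.\end{aligned}$$
Apply Lemma 3.2 with parameter $6\Lambda^2$. The resulting space $\mathcal V^{nc}$ has codimension at most $C\Lambda^dM$, and on it $q_U(v)\ge q_{U+\omega}(v_0)$. ∎

## 4. Spectral estimates on a single cell

We work in setting (F3), with complex-valued functions. For $D\in\{P,E,\mathbb T\}$, let $H_D$ be $-\Delta$, with Dirichlet conditions when $D$ has a boundary. Let $\nu_D(U)$ be the number of negative eigenvalues of $H_D-U$.

Put $\eta=1/k$ and $J=d+2$. A Lipschitz function $V$ is a *weight of size* $\beta\in[\eta,2]$ if
$$\eta\le V\le\beta,\qquad|\nabla V|\le(d+1)\beta V.$$

### 4.1. Resolvent estimates

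We use the multiplier method of Morawetz, in the form developed in [22, 26]. It relies on two standard facts about Lipschitz sets.

First, there is a smooth compactly supported field $Y$ with $Y\cdot n\le-1$ almost everywhere on the undilated boundary, where $n$ is the outer normal [15, Lemma 1.5.1.9].

Second, if $u\in H^1_0(P)$ and $\Delta u\in L^2(P)$, then $\partial_nu\in L^2(\partial P)$. Moreover, Rellich's identity holds for every smooth real field $X$ [23, Chapter 5]:
$$\int_{\partial P}X\cdot n\,|\partial_nu|^2=\operatorname{Re}\int_P\big(2\nabla\bar u\cdot DX\nabla u-\operatorname{div}X\,|\nabla u|^2+2\Delta u\,X\cdot\nabla\bar u\big).$$

**Lemma 4.1.** *Let $D\in\{P,\mathbb T\}$, let $V$ be a weight of size $\beta$, and let $1\le j\le J$. Let $r$ be the distance to a point of $D$, and suppose that $|f|\le e^{-r}$. Put*
$$u=(H_D-1-ijV)^{-1}f,\quad \mathcal E=|u|^2+|\nabla u|^2,\quad\psi=(\ell^2+r^2)^{1/2},\quad\phi_\ell=\ell^2\psi^{-3}.$$
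*There is a constant $\ell_0$ such that, for all $\ell\ge\ell_0$,*
$$\int(V+\phi_\ell)\mathcal E\le C.\tag{4.1}$$
*If $D=\mathbb T$, then also*
$$\int\phi_\ell|\partial_ru-iu|^2\le C(\beta+\ell^{-1}).\tag{4.2}$$

*Proof.* Let $U=jV$. Testing the equation with $\phi\bar u$, for a real Lipschitz function $\phi$, gives
$$\int\phi(|\nabla u|^2-|u|^2)=\operatorname{Re}\int(\phi f-\nabla\phi\cdot\nabla u)\bar u,\tag{4.3}$$
$$\int\phi U|u|^2=\operatorname{Im}\int(\nabla\phi\cdot\nabla u-\phi f)\bar u.\tag{4.4}$$
Set $I=\int|f|\mathcal E^{1/2}$. Taking $\phi=1$ in (4.4) and $\phi=V$ in (4.3), we get $\int V\mathcal E\le CI$.

If $X\cdot n\le0$ on $\partial D$, Rellich's identity and (4.3) with $\phi=\operatorname{div}X$ yield
$$\operatorname{Re}\int\nabla\bar u\cdot DX\nabla u\le\frac14\int(\Delta\operatorname{div}X)|u|^2+\int U\operatorname{Im}(\bar uX\cdot\nabla u)+\operatorname{Re}\int f\big(X\cdot\nabla\bar u+\tfrac12\bar u\operatorname{div}X\big).\tag{4.5}$$
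On $P$, choose $X=\nabla\psi+Y(\cdot/k)$ and put $\epsilon=k^{-1}$. On $\mathbb T$, choose $X=\zeta\nabla\psi$ and put $\epsilon=k^{-2}$, where $0\le\zeta\le1$ is a smooth cutoff between $r=k^2/4$ and $r=k^2/3$. In both cases $X$ and $\operatorname{div}X$ are bounded, and
$$\tfrac12(DX+DX^T)\ge\phi_\ell-C\epsilon,\qquad|\Delta\operatorname{div}X|\le C\ell^{-2}\phi_\ell+C\epsilon.$$
Since $\epsilon\le V$, inequality (4.5) gives
$$\int\phi_\ell|\nabla u|^2\le C\ell^{-2}\int\phi_\ell|u|^2+CI.$$
We have $|\nabla\phi_\ell|\le3\phi_\ell/\ell$. Hence (4.3) with $\phi=\phi_\ell$ implies $\int\phi_\ell\mathcal E\le CI$ for $\ell\ge\ell_0$. The choice $\ell=\ell_0$ shows that $I\le CI^{1/2}$, which proves (4.1).

Now let $D=\mathbb T$ and $\theta=r/\psi$. Then $|X|\le\theta\le r/\ell$ and $\nabla\theta=\phi_\ell\nabla r$. Also $|\operatorname{div}X|\le C(\ell^{-1}+\epsilon)$, and (4.1) gives $\epsilon\int\mathcal E\le C\eta\le C\beta$. We apply (4.5), then (4.3) with $\phi_\ell$, then (4.4) with $\theta$. Up to errors $O(\beta+\ell^{-1})$, they give
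$$2\int\phi_\ell|\nabla u|^2\le\int\theta U\mathcal E,\qquad\int\phi_\ell|u|^2=\int\phi_\ell|\nabla u|^2,\qquad\operatorname{Im}\int\phi_\ell\bar u\,\partial_ru=\int\theta U|u|^2.$$
Expanding the square, we obtain
$$\int\phi_\ell|\partial_ru-iu|^2\le\int\theta U(|\nabla u|^2-|u|^2)+C(\beta+\ell^{-1}).$$
Finally, $|\nabla(\theta U)|\le C(\beta+\ell^{-1})V$. So (4.3) with $\phi=\theta U$ and (4.1) prove (4.2). ∎

### 4.2. Local densities

Consider the self-adjoint operator $\mathsf B_V=V^{-1/2}(H_D-1)V^{-1/2}$. The number of its eigenvalues below $t$ is $\nu_D(1+tV)$.

Let $G$ be a real rational function with $G(t)=O(|t|^{2-2J})$ at infinity. Suppose that its poles are simple and lie in $\{ij:1\le|j|\le J\}$. Then $G(\mathsf B_V)$ is of trace class.

**Lemma 4.2.** *For $D\in\{P,\mathbb T\}$, the operator $G(\mathsf B_V)$ has a continuous kernel. Write its diagonal as $Ve_V$.*

1. *We have $|e_V|\le C$.*
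2. *If $D=\mathbb T$ and $V,V'$ both have size $\beta$, then $|e_V-e_{V'}|\le C\beta^{1/3}$.*
3. *If moreover $V'\equiv\beta$ and $V=\beta$ within distance $R$ of $x$, then $|e_V(x)-e_\beta(x)|\le Ce^{-c\beta R}$.*

*Proof.* Write $G(t)=\sum_jb_j(t-ij)^{-1}$ and $L_j=H_D-1-ijV$. Then
$$G(\mathsf B_V)=V^{1/2}\sum_jb_jL_j^{-1}\,V^{1/2},\qquad L_j^{-1}=\int_0^1e^{-tL_j}dt+e^{-L_j/2}L_j^{-1}e^{-L_j/2}.$$
The decay of $G$ implies that $\widehat G(s)=\sum_jb_je^{ijs}$ is $O(|s|^{2d+1})$.

Let $\mathsf w^t_{x,y}$ be the conditional Wiener measure whose total mass is the heat kernel of $H_D$. The Feynman–Kac formula gives
$$e_V(x)=\int_0^1e^t\int\widehat G\Big(\int_0^tV(\xi_s)\,ds\Big)\,d\mathsf w^t_{x,x}(\xi)\,dt+\sum_jb_j\int g_j\,L_j^{-1}g_j,\tag{4.6}$$
where $g_j=e^{-L_j/2}(x,\cdot)$. The same representation off the diagonal shows that the kernel is continuous. Terms with $j<0$ are complex conjugates of terms with $j>0$.

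The first term in (4.6) is $O(\beta)$. With $r=\operatorname{dist}(\cdot,x)$, Gaussian bounds give $|g_j|\le Ce^{-r}$. Assertion 1 follows from (4.1).

For assertion 2, replacing $V$ by $V'$ changes $g_j$ by $O(\beta e^{-r})$. By (4.1), it suffices to estimate $\int g(u-v)$, where $g=g_j$ and $u,v$ solve the equations with source $g$ and weights $V,V'$.

Let $\ell=\max(\ell_0,\beta^{-2/3})$, and let $\chi(r)$ decrease linearly from $1$ at $r=\ell$ to $0$ at $r=2\ell$. Green's formula gives
$$\int\chi g(u-v)=\int\chi'\big[u(\partial_r-i)v-v(\partial_r-i)u\big]+ij\int\chi(V-V')uv.$$
Since $\phi_\ell\ge c/\ell$ for $r\le2\ell$, Lemma 4.1 bounds the right-hand side by $C(\beta+\ell^{-1})^{1/2}+C\beta\ell\le C\beta^{1/3}$. The integral with $1-\chi$ is $O(e^{-\ell/2})$.

For assertion 3, only paths that leave the ball of radius $R$ distinguish the two weights. So the first term of (4.6) changes by $O(e^{-R})$, and $g_j$ changes by $O(e^{-R-r})$. With $u,v$ as above, the resolvent identity gives
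$$\Big|\int g(u-v)\Big|\le C\beta\int_{\{r\ge R\}}|u||v|.$$
For small fixed $c$, identities (4.3) and (4.4) for $v$, with $\phi=e^{4c\beta r}$, give $\beta\int e^{4c\beta r}|v|^2\le C$. Estimate (4.1) with $\ell=\max(\ell_0,\beta^{-1})$ gives $\beta\int e^{-2c\beta r}|u|^2\le C$. The Cauchy–Schwarz inequality completes the proof. ∎

Below we compute traces by integrating the diagonal of a continuous kernel, as justified in [8].

### 4.3. The counting function of a cell

**Theorem 4.3.** *For fixed $n>0$ and $s\in\mathbb R$,*
$$\nu_P(n^2+s\omega)=c_dn^d|P|+O(M).$$

*Proof.* A further dilation by $n$ changes $\omega$ by bounded factors. By monotonicity we may therefore assume that $n=1$.

Let $\rho(t)=C\prod_{j=1}^J(t^2+j^2)^{-1}$ be normalized by $\int\rho=1$, and put $F(t)=\int_t^\infty\rho$. Define
$$\mathcal A_D(V,s)=\int\rho(t)\,\nu_D(1+tV+s\omega)\,dt=\operatorname{Tr}F\big(V^{-1/2}(H_D-1-s\omega)V^{-1/2}\big).$$
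Averaging a coupling constant against a rational density, so that it becomes imaginary, is the device of Lloyd's model [20]. For $0\le b\le1$, the weight
$$V_b=\eta+b\,(1+b\operatorname{dist}(\cdot,E))^{-d-1}$$
has size $\beta=\eta+b$. With $\kappa=1+\eta$, we have $V_1=\eta+\omega$ on $P$ and $V_1=\kappa$ on $E$.

*Step 1: perturbations near the boundary.* Apply Lemma 4.2 on $P$ with $G(t)=\prod_{j<J}(t^2+j^2)^{-1}$. It gives $\operatorname{Tr}G(\mathsf B_{V_1})\le C\int_PV_1\le CM$. Since $G>0$,
$$|\nu_P(1+tV_1)-\nu_P(1)|\le C(1+|t|)^{2J-2}M.$$
As $0\le\omega\le V_1$, it follows for each fixed $s$ that
$$\nu_P(1+s\omega)=\nu_P(1)+O(M),\qquad\mathcal A_P(V_1,s)=\nu_P(1)+O(M).\tag{4.7}$$

*Step 2: changing the weight on the torus.* Take $G(t)=t\rho(t)$. Let $t_i,u_i$ solve $(H_{\mathbb T}-1)u_i=t_iV_bu_i$ with $\int V_b|u_i|^2=1$. Along analytic branches in $b$, we have $\dot t_i=-t_i\int\dot V_b|u_i|^2$. For fixed $k$, the bound $|\dot t_i|\le C_k|t_i|$ justifies termwise differentiation. Hence
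$$\frac{d}{db}\mathcal A_{\mathbb T}(V_b,0)=\int\dot V_b\,e_{V_b}.$$
For a constant weight $\beta$, the density $e_\beta$ is constant. The function $\vartheta(\beta)=\mathcal A_{\mathbb T}(\beta,0)/|\mathbb T|$ therefore satisfies $\vartheta'=e_\beta$. Since $\dot V_b=1$ on $E$,
$$\frac d{db}\big[\mathcal A_{\mathbb T}(V_b,0)-\mathcal A_{\mathbb T}(\beta,0)\big]=\int\dot V_b(e_{V_b}-e_\beta)+e_\beta\int_P\dot V_b-|P|e_\beta.$$

By (3.1),
$$\int_P|\dot V_b|\le C\min(M/b,k^d)\le CM/\beta,\qquad\int_Ee^{-c\beta\delta}\le CM/\beta.$$
On $E$, the geometric mean of assertions 2 and 3 of Lemma 4.2 gives $|e_{V_b}-e_\beta|\le C\beta^{1/6}e^{-c\beta\delta}$. So the first term is $O(M\beta^{-5/6})$, which is integrable in $b$.

In the second term we use $e_\beta=e_\eta+O(\beta^{1/3})$. Its integral in $b$ is then $e_\eta\int_P\omega+O(M)=O(M)$. Since $V_0=\eta$, we conclude that
$$\mathcal A_{\mathbb T}(V_1,0)-\mathcal A_{\mathbb T}(\kappa,0)=|P|\big(\vartheta(\eta)-\vartheta(\kappa)\big)+O(M).\tag{4.8}$$

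*Step 3: decoupling.* Apply Theorem 3.3 to (F3) with $U=1+tV$, and integrate against $\rho$. For $V=V_1$ and for $V=\kappa$,
$$\mathcal A_P(V,0)+\mathcal A_E(\kappa,0)\le\mathcal A_{\mathbb T}(V,0)\le\mathcal A_P(V,1)+\mathcal A_E(\kappa,1)+CM.$$
For $D\in\{P,E\}$ and $0\le s\le1$, we have
$$0\le\partial_s\mathcal A_D(\kappa,s)\le C\operatorname{Tr}\omega(H_D-s\omega+2)^{-2J}\le C\int\omega\le CM.$$
Here the kernel of the resolvent power is bounded because $e^{-t(H_D-s\omega)}$ is dominated pointwise by $e^te^{-tH_{\mathbb T}}$.

Subtract the estimates for the two weights. The terms from $E$ cancel, and (4.7) and (4.8) give
$$\nu_P(1)=\mathcal A_P(\kappa,0)+|P|\big(\vartheta(\eta)-\vartheta(\kappa)\big)+O(M).\tag{4.9}$$

*Step 4: the volume terms.* Let $\vartheta_\infty(\beta)=c_d\int\rho(t)(1+t\beta)_+^{d/2}dt$. Counting lattice points gives $\vartheta=\vartheta_\infty+O(k^{-2})$, and $\vartheta_\infty(\eta)=c_d+O(\eta)$. By (2.4),
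$$\big|\operatorname{Tr}(\lambda-H_P)_+-L_{1,d}|P|\lambda^{1+d/2}\big|\le CM\lambda^{(d+1)/2}\qquad(\lambda>0).$$
One integration by parts in $t$ then gives $\mathcal A_P(\kappa,0)=|P|\vartheta_\infty(\kappa)+O(M)$. Since $\eta|P|\le CM$, identity (4.9) becomes $\nu_P(1)=c_d|P|+O(M)$. Together with (4.7), this proves the theorem. ∎

## 5. Asymptotic analysis and remainder estimates

The statements in this section and the next refer to the original, undilated domain.

### 5.1. The Maxwell problem

**Theorem 5.1.** *Under assumption (A0), as $k\to\infty$,*
$$N_{\rm M}(k)=(d-1)\,c_d\,k^d\sum_P(\varepsilon_P\mu_P)^{d/2}|P|+O(k^{d-1}).$$
*In particular, an empty Lipschitz cavity in $\mathbb R^3$ satisfies*
$$N_{\rm M}(k)=\frac{|\Omega|}{3\pi^2}k^3+O(k^2).$$

*Proof.* After dilation, $N_1$ and $N_2$ are the indices of $q_U$ on $\mathcal V$, with $U=\varepsilon$ in (F1) and $U=\varepsilon^2\mu$ in (F2). In both cases $U/\alpha_P=\varepsilon_P\mu_P$ on $P$. Theorem 3.3 gives
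$$m\sum_P\nu_P(\varepsilon_P\mu_P)\le\operatorname{ind}(q_U;\mathcal V)\le m\sum_P\nu_P(\varepsilon_P\mu_P+\alpha_P^{-1}\omega)+CM.$$
By Theorem 4.3, both sides equal $m\,c_d\sum_P(\varepsilon_P\mu_P)^{d/2}|P|+O(M)$. Since $m=d$ in (F1) and $m=1$ in (F2), the assertion follows from (2.3). ∎

### 5.2. The Stokes problem

The no-slip condition is not preserved by the Helmholtz decomposition. A second family of moments allows us to restore it locally.

**Theorem 5.2.** *On every bounded Lipschitz domain, as $k\to\infty$,*
$$N_{\rm S}(k)=(d-1)\,c_d|\Omega|k^d+O(k^{d-1}).$$

*Proof.* Take the single cell $\Omega$ and $\varepsilon=\mu=1$. Put
$$q(v)=\|\operatorname{curl}v\|^2+\|\operatorname{div}v\|^2-\|v\|^2,\qquad|v|_\omega^2=\int\omega|v|^2.$$
On $H^1_0(\Omega)^d$ we have $q(v)=\|\nabla v\|^2-\|v\|^2$. Since $\mathcal S\subset\mathcal X_c$, it follows that $N_{\rm S}\le N_{\rm M}$. Theorem 5.1 thus gives the upper bound.

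*Step 1: restoring the boundary condition.* Let $\chi=\min(1,(\delta-3)_+)$. Partition $\{3<\delta<4\}$ into $O(M)$ measurable sets $S_i$. We can arrange that $S_i$ lies in a unit ball $B_i\subset\{2<\delta<5\}$, and that these balls have bounded overlap.

Suppose that $v\in\mathcal X_c$ satisfies
$$\int_{S_i}\nabla\chi\cdot v=0\qquad\text{for all }i.\tag{5.1}$$
Bogovskiĭ's operator [7] gives fields $b_i\in H^1_0(B_i)^d$, linear in $v$, with
$$\operatorname{div}b_i=1_{S_i}\nabla\chi\cdot v,\qquad\|b_i\|_{H^1}\le C\|v\|_{L^2(S_i)}.$$
Then $\mathcal Cv=\chi v-\sum_ib_i$ belongs to $\mathcal S$ and equals $v$ where $\delta\ge5$. Hence
$$q(\mathcal Cv)\le q(v)+C_0\big(|v|_\omega^2+|\operatorname{curl}v|_\omega^2\big).\tag{5.2}$$

*Step 2: a weighted estimate.* Let $K=2C_0$ and $s\ge0$. Suppose that $z\in H^1_0(\Omega)$ and $y=(H_\Omega+s\omega-1)z\in L^2$. Testing with $\omega z$ and using $|\nabla\omega|\le C\omega$, we find
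$$|\nabla z|_\omega^2\le2\|y\|\,|z|_\omega+C|z|_\omega^2.$$
So there is a constant $K'$, independent of $s$, such that
$$K\big(|z|_\omega^2+|\nabla z|_\omega^2\big)\le\tfrac12\|y\|^2+K'|z|_\omega^2.\tag{5.3}$$

*Step 3: the trial space.* Let $Z$ be spanned by the eigenfunctions of $H_\Omega+K'\omega$ with eigenvalue below $1$. Theorem 4.3 gives $\dim Z=c_d|\Omega|+O(M)$.

Let $0\ne u\in Z^d$ and $y=(H_\Omega+K'\omega-1)u$. The eigenvalues involved lie in $(0,1)$, so $\|y\|^2\le-(y,u)$. By (5.3),
$$q(u)+K\big(|u|_\omega^2+|\nabla u|_\omega^2\big)\le(y,u)+\tfrac12\|y\|^2<0.\tag{5.4}$$

Decompose $u=v+\nabla\varphi$, with $v\in\mathcal X_c$ and $\varphi$ in the domain of $H_\Omega$. For $y'=(H_\Omega-1)\varphi$, we have $q(\nabla\varphi)=\|y'\|^2+(y',\varphi)$. Inequality (5.3) with $s=0$ gives
$$q(\nabla\varphi)-K|\nabla\varphi|_\omega^2\ge\|\nabla\varphi\|^2-\int(1+K'\omega)\varphi^2.\tag{5.5}$$
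The right-hand side is nonnegative after $\nu_\Omega(1+K'\omega)=c_d|\Omega|+O(M)$ linear conditions on $u$. We impose these conditions together with (5.1). The remaining subspace of $Z^d$ has dimension at least $(d-1)c_d|\Omega|-CM$.

Now $q(v)=q(u)-q(\nabla\varphi)$ and $|\operatorname{curl}v|^2=|\operatorname{curl}u|^2\le2|\nabla u|^2$. For nonzero $u$ in that subspace, (5.2), (5.4) and (5.5) yield
$$q(\mathcal Cv)\le\Big[q(u)+K\big(|u|_\omega^2+|\nabla u|_\omega^2\big)\Big]-\Big[q(\nabla\varphi)-K|\nabla\varphi|_\omega^2\Big]<0.$$
Thus $u\mapsto\mathcal Cv$ is injective, and $q$ is negative definite on its image in $\mathcal S$. This proves the lower bound. ∎

**Remark 5.3.** On a simply connected planar domain, the stream function identifies (2.2) with the buckling problem for the clamped plate. Theorem 5.2 therefore applies to that problem as well.

## 6. The boundary term

### 6.1. Two-term asymptotics for an empty cavity

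The proof below adapts the approach of [9, 13], which combines local flatness at almost every boundary point with a Tauberian step. Theorem 5.1 supplies the Tauberian bound.

**Theorem 6.1.** *Let $\Omega$ be bounded and Lipschitz, and let $\varepsilon=\mu=1$. For every $\gamma>0$, the eigenvalues of (2.1) satisfy*
$$\sum_j(k^2-\lambda_j)_+^\gamma=(d-1)L_{\gamma,d}|\Omega|k^{d+2\gamma}+\frac{3-d}{4}L_{\gamma,d-1}|\partial\Omega|k^{d-1+2\gamma}+o(k^{d-1+2\gamma}).$$

*Proof. Step 1: locality.* Let $f$ be an even Schwartz function whose Fourier transform is supported in $[-R,R]$. Put $f_p=(2\pi)^{-p}\int_{\mathbb R^p}f(|\xi|)\,d\xi$. Let $\mathcal H$ be the operator of (F1) on the dilated domain. For bounded $\chi$, define
$$\tau(\chi)=\operatorname{Tr}\chi f(\sqrt{\mathcal H})-d\,f_d\int_\Omega\chi.$$
Here $|\sigma(\xi)v|=|\xi||v|$, so $\cos(t\sqrt{\mathcal H})$ propagates with speed at most one; see [30]. By uniqueness for the wave equation, $\tau(\chi)$ depends only on the domain within distance $R+1$ of the support of $\chi$. In particular, it vanishes if $\chi=0$ on $\{\delta\le R+1\}$.

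On a half-space, reflection identifies $\mathcal H$ with $d-1$ Dirichlet Laplacians and one Neumann Laplacian. By the method of images, $\tau$ then has a density depending only on $\delta$. Its integral per unit boundary area is $(2-d)f_{d-1}/4$.

*Step 2: blow-up.* Let $\zeta_0$ belong to a smooth partition of unity near the undilated boundary, supported in a chart where the domain is $\{x_d>h(x')\}$. Choose $\zeta\in C_c(\mathbb R^{d-1})$ with integral one. For a large fixed $R_1$, set
$$\chi_y(x)=\zeta_0(x/k)\,\zeta(x'-ky)\,1_{\{x_d-kh(x'/k)<R_1\}}.$$
Then $\tau(\zeta_0(\cdot/k))=M\int\tau(\chi_y)\,dy$.

Let $y$ be a Lebesgue point of $\nabla h$. The functions $h_k(z')=k\big(h(y+z'/k)-h(y)\big)$ converge in $H^1_{\rm loc}$ to $\nabla h(y)\cdot z'$. By locality, we may compute $\tau(\chi_y)$ on a translate of
$$\{|z'|_\infty<R_2,\ 0<z_d-h_k(z')<R_2\},$$
with $R_2$ large and fixed.

Pull this set back to a fixed box by the shear defined by $h_k$. The mass form becomes $(\varepsilon_kv,v)$, and the energy becomes
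$$(\mu_k^{-1}\operatorname{curl}v,\operatorname{curl}v)+\|\operatorname{div}\varepsilon_kv\|^2.$$
The matrices $\varepsilon_k,\mu_k$ are uniformly bounded and positive definite. They converge in measure to the constant matrices $\varepsilon_\infty,\mu_\infty$ of the linear shear. We need two properties of these forms.

- *Compactness.* Suppose that $v_k$ has bounded mass and energy. Write $v_k=u_k+\nabla p_k$, with $\operatorname{div}u_k=0$ and $p_k\in H^1_0$. On the box, $u_k$ is bounded in $H^1$. Along a subsequence, $u_k$ therefore converges in $L^2$, and $\operatorname{div}\varepsilon_k\nabla p_k$ converges in $H^{-1}$. Hence $p_k$ converges in $H^1$ and $v_k$ converges in $L^2$. The energy is lower semicontinuous along such sequences.
- *Approximation.* Given $v$ in the limit space, solve $\operatorname{div}\varepsilon_k\nabla p_k=\operatorname{div}(\varepsilon_\infty-\varepsilon_k)v$ in $H^1_0$. Then $v+\nabla p_k\to v$ in $L^2$, and the energies converge.

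By the min–max principle, the eigenvalues and spectral projections converge. The proof of Lemma 3.1 also bounds the $j$th eigenvalue below by $cj^{2/d}-C$, uniformly in $k$ and $y$. So $\tau(\chi_y)$ is uniformly bounded and converges to its half-space value,
$$\zeta_0(y,h(y))\,(1+|\nabla h(y)|^2)^{1/2}\,\frac{2-d}{4}f_{d-1}.$$

We integrate in $y$ by dominated convergence and sum over the charts. We then subtract the scalar Dirichlet trace, using (2.3). By (2.4), integrated against the second derivative of $\lambda\mapsto f(\sqrt\lambda)$, that trace has boundary coefficient $-f_{d-1}/4$. In the original variables, we obtain
$$\sum_jf(\sqrt{\lambda_j}/k)=(d-1)f_d|\Omega|k^d+\frac{3-d}4f_{d-1}|\partial\Omega|k^{d-1}+o(k^{d-1}).\tag{6.1}$$

*Step 3: Riesz means.* For $t\ge1$, let
$$\mathcal R(t)=t^{1-d}\big(N_{\rm M}(t)-(d-1)c_d|\Omega|t^d\big)-\frac{3-d}4c_{d-1}|\partial\Omega|,$$
and let $\mathcal R(t)=0$ for $t<1$. This function is bounded by Theorem 5.1. Formula (6.1) implies
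$$\int_0^\infty\mathcal R(kt)\,t^{d-1}f'(t)\,dt\to0\qquad(k\to\infty).$$
The functions $t^{d-1}f'(t)$ are dense in $L^1(0,\infty)$, because the admissible $f$ are dense among the even Schwartz functions. The limit is therefore zero for every integrable kernel. The kernel $t^d(1-t^2)^{\gamma-1}1_{\{t<1\}}$ gives the assertion. ∎

Consequently, when $d\ne3$, the remainder in Theorem 5.1 is not $o(k^{d-1})$ for any empty cavity.

### 6.2. Optimality for the Stokes problem

We strengthen the Berezin–Li–Yau bound for the Stokes operator [16] by a boundary term, in the spirit of [18].

**Theorem 6.2.** *On no bounded Lipschitz domain is the remainder in Theorem 5.2 of order $o(k^{d-1})$.*

*Proof.* We work in $L^2(\mathbb R^d)^d$ with the dilated domain. Let $\mathsf P$ project onto the Stokes eigenfunctions with $\lambda_j<1$, extended by zero. Let $\Pi$ be the Leray projection and $H=-\Delta$. Since $\mathsf P\le1_\Omega$ and $\mathsf P\le\Pi$, the deficit
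$$\mathcal K=(d-1)L_{1,d}|\Omega|-\sum_j(1-\lambda_j)_+$$
is a sum of two nonnegative terms:
$$\mathcal K=\operatorname{Tr}(1_\Omega-\mathsf P)(1-H)_+\Pi+\operatorname{Tr}\mathsf P(H-1)_+.$$
With $\mathsf Q=\Pi1_{\{H<1/2\}}$ and $\mathsf Q'=1_{\{H<2\}}$, the Hilbert–Schmidt norms satisfy
$$\|(1_\Omega-\mathsf P)\mathsf Q\|_{\rm HS}^2\le2\mathcal K,\qquad\|\nabla(1-\mathsf Q')\mathsf P\|_{\rm HS}^2\le2\mathcal K.$$

For $r\le1$, the layer $\Sigma_r=\Omega\cap\{\delta<r\}$ has measure comparable to $rM$. Moreover, $\|u\|_{L^2(\Sigma_r)}\le Cr\|\nabla u\|_{L^2(\Sigma_{Cr})}$ for $u\in H^1_0(\Omega)$. Splitting the frequencies with $\mathsf Q'$, we get
$$\|1_{\Sigma_r}\mathsf P\|_{\rm HS}^2\le Cr^2(rM+\mathcal K).$$
Therefore
$$crM\le\|1_{\Sigma_r}\mathsf Q\|_{\rm HS}^2\le2\|1_{\Sigma_r}\mathsf P\|_{\rm HS}^2+4\mathcal K\le Cr^3M+C\mathcal K.$$
A small fixed $r$ gives $\mathcal K\ge cM$. A remainder $o(k^{d-1})$ would instead give $\mathcal K=o(M)$ by integration. ∎

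## 7. Conclusions

We proved Weyl's law with remainder $O(k^{d-1})$ for the Stokes problem on Lipschitz domains and for the Maxwell problem in Lipschitz cavities with piecewise homogeneous isotropic filling. The reduction to scalar problems uses $O(k^{d-1})$ moment conditions and a second-order bound on the conformity error.

The order of the remainder is optimal for the Stokes problem, and for empty cavities when $d\neq3$. For an empty cavity in three dimensions, the area term vanishes in every Riesz mean of positive order. We have not decided whether the unaveraged remainder is then always $o(k^2)$. Anisotropic and continuously varying media are also not covered.
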